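# On the Competitive Ratio of Online Metric Matching with Independent Arrivals

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider online metric matching when the $n$ requests are drawn independently from arbitrary, possibly different, distributions. For identical distributions, a constant competitive ratio was obtained recently. For different distributions, it was open whether any algorithm can beat the $\Omega(\log n)$ lower bound of the adversarial and random-order models, even if the distributions are known.

We give an $O(\sqrt{\log n}\,(\log\log n)^{3/2})$-competitive algorithm for every metric space, which needs only one sample from each distribution. In Euclidean spaces of any dimension, it is $O(\sqrt{\log n})$-competitive. A construction of Peserico and Scquizzato shows that $\Omega(\sqrt{\log n})$ is necessary. The optimal ratio is therefore $(\log n)^{1/2+o(1)}$ for general metrics and $\Theta(\sqrt{\log n})$ for Euclidean ones.

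## 1 Introduction

Metric matching is one of the basic problems of online computation. There are $n$ servers in a metric space, and $n$ requests arrive one by one. Each request must be assigned at once to an unused server, at a cost equal to their distance. Against an adversary, the optimal deterministic ratio is $2n-1$ [13, 15]. Randomization gives $O(\log^2 n)$ in general [2] and $O(\log n)$ in doubling metrics [11]. No algorithm beats $\Omega(\log n)$ [17], even when the requests come in random order [20].

To go below this bound, one assumes that the requests come from a distribution. For i.i.d. requests, Gupta et al. [10] achieved $O((\log\log\log n)^2)$, and Harada [12] extended this to unknown distributions. Three recent papers improved the ratio to a constant [7, 8, 23].

The picture is different when each request has its own distribution, as in prophet inequalities. The i.i.d. algorithms keep the set of free servers uniformly random, which is the wrong goal when demand moves over time. The closest work is by Li, Vitercik and Yang [16]. With one sample per distribution, they obtain a constant ratio in $[0,1]^d$ for fixed $d\neq 2$, provided that all densities are bounded by a constant. They note that no $o(\log n)$ ratio was known earlier for a nontrivial metric beyond the i.i.d. case. To our knowledge, none is known for arbitrary distributions in general or Euclidean metrics.

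Our approach shares an idea with the coresets of Cohen-Addad and Li [6] for capacitated clustering. Following Chen [5], they split the clients into *rings* around a few centers. They make the demands in a ring independent, and let the ring center absorb the resulting imbalance. A unit of demand then changes the cost of the min-cost flow by at most the radius of the ring, however far it has to travel. A martingale argument shows that these changes mostly cancel, and the errors are added up ring by ring.

### 1.1 Our Results

In our online algorithm, spare servers absorb the imbalance, as the ring center does in [6], and a ring of radius $R$ with $m$ requests costs $O(R\sqrt m)$. This gives our main result.

**Theorem 1.** *There is a polynomial-time randomized algorithm for online metric matching with independent arrivals that uses one sample from each distribution and is $O(\sqrt{\log n}\,(\log\log n)^{3/2})$-competitive in every metric space.*

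For Euclidean inputs we remove the second factor.

**Theorem 2.** *In Euclidean space, the same algorithm is $O(\sqrt{\log n})$-competitive. The constant does not depend on the dimension.*

The lower bound of Peserico and Scquizzato for the line uses independent requests, so it applies to this model. Appendix B recalls their argument.

**Theorem 3** ([19])**.** *Every algorithm for independent arrivals has ratio $\Omega(\sqrt{\log n})$, even on the line and with known distributions.*

Thus Theorem 2 is tight. Theorem 1 is tight up to the factor $(\log\log n)^{3/2}$, and we do not know whether this factor is needed. Unlike [16], we use the knowledge of which sample belongs to which request.

Two differences separate these results from [6]. First, the demand at a ring center in [6] is fictitious and may be negative, whereas an online algorithm needs real servers there. We borrow them from the requests that will arrive last (Section 2). Second, the offline matching also benefits from cancellation, so we need a lower bound on it that adds up rings of all radii (Section 3).

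### 1.2 Preliminaries

**Definition 4.** In *online metric matching with independent arrivals*, we are given a metric $d$ and a multiset $X$ of $n$ servers. Requests $R_t\sim\mathcal D_t$ arrive in the order $t=1,\dots,n$. The algorithm first receives samples $S_t\sim\mathcal D_t$, and all $2n$ points are independent. Let $\mathsf{match}$ denote the cost of a minimum perfect matching, and let $\mathrm{OPT}=\mathbb E\,\mathsf{match}(X,R)$. An algorithm is *$c$-competitive* if its expected cost is at most $c\cdot\mathrm{OPT}$.

We use a symmetrization familiar from single-sample prophet inequalities [21]. When $R_t$ arrives, the algorithm draws a uniform sign $\varepsilon_t$. It sets $(a_t,b_t)=(R_t,S_t)$ if $\varepsilon_t=1$, and $(a_t,b_t)=(S_t,R_t)$ otherwise. Conditioned on all the pairs $(a_t,b_t)$, the signs are still independent and uniform.

Unless we say otherwise, **the pairs are fixed and only the signs are random**. We call $a_t,b_t$ the *endpoints* of pair $t$, and $P$ is the set of all endpoints. Put
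$$\ell_t=d(a_t,b_t),\qquad \ell=\max_t\ell_t,\qquad \Delta=\mathbb E_\varepsilon\,\mathsf{match}(R,S).$$
We may assume $\ell>0$. *Level* $j\in\mathbb Z$ has radius $r_j=40^j$.

**Definition 5.** For $p\in P$, let $U_j(p)$ be the set of all $t$ such that $\ell_t>4r_j$ and an endpoint of pair $t$ is within distance $r_j$ of $p$. Let $D_j$ be the maximum of $\sum_{p\in V}\sqrt{|U_j(p)|}$ over all $V\subseteq P$ with pairwise distances greater than $4r_j$. The *ring cost* is $\Psi=\sum_j r_jD_j$.

We have $D_j\le 2n$, and $D_j=0$ when $4r_j\geq\ell$. The largest $j$ with $4r_j<\ell$ has $D_j\ge1$, so $\ell\le160\Psi$.

The *Gaussian width* of a bounded set $T$ in a Euclidean space is $\mathsf w(T)=\mathbb E\sup_{z\in T}\langle g,z\rangle$, where $g$ is a standard Gaussian vector. We use the following standard properties (see [3]).

**Fact 6.**

1. The width is invariant under translation and additive under Minkowski sums.
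2. (Sudakov–Fernique) If $h$ is $c$-Lipschitz, then $\mathsf w(h(T))\le c\,\mathsf w(T)$.
3. If $T_1,\dots,T_m$ lie in one ball of radius $s$, then $\mathsf w(\bigcup_i T_i)\le\max_i\mathsf w(T_i)+s\sqrt{2\ln m}$. In particular, $m$ points in such a ball have width at most $s\sqrt{2\ln m}$.
4. For a uniform sign vector $\varepsilon$, we have $\mathbb E\sup_{z\in T}\langle\varepsilon,z\rangle\le2\,\mathsf w(T)$.

## 2 An Online Algorithm from Rings

The algorithm keeps an imaginary position and a label for each unused server. As in [16, 22], it starts from a minimum matching between $X$ and $S$. The server matched to $S_t$ is moved to $S_t$ and gets label $t$.

Afterwards, the algorithm may move a server, paying the distance, or exchange the labels of two servers for free. In step $t$ it must bring label $t$ to $R_t$. It then assigns the request to the server with that label. By the triangle inequality, the true cost is at most $\mathsf{match}(X,S)$ plus the later movement. This section proves the following bound.

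**Theorem 7.** *There is a polynomial-time online algorithm whose expected movement after the initial matching is $O(\Psi)$.*

### 2.1 Single ring case

Suppose that many labels must travel between a ring center $p$ and a nearby point $p'$, each in a random direction. We join $p$ and $p'$ by an *edge* with $w$ *slots*. Each slot sits at one end of the edge and holds a spare label.

Consider a label that wants to cross. If some slot sits at the far end, the label is exchanged with the label in that slot. It has now crossed for free, and the slot sits at the near end. If no slot sits at the far end, the crossing is *blocked*, and we pay for the move.

**Lemma 8.** *Among at most $w^2$ crossings with independent uniform directions, at most $2w$ are blocked in expectation.*

*Proof.* Let $z$ be the number of slots at $p$, and let $Y=(z-w/2)^2$. If $0<z<w$, a crossing is not blocked, and it raises $Y$ by $1$ in expectation. If $z\in\{0,w\}$, it is blocked with probability $1/2$, and otherwise it changes $Y$ by $1-w$. In both cases the expected change is $1-(w+1)\Pr[\text{blocked}]$. Since $0\le Y\le w^2/4$, the expected number of blocked crossings is at most $(w^2+w^2/4)/(w+1)$. ∎

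### 2.2 Multiple rings case

We now build, online, a network of such edges and a route between $a_t$ and $b_t$ for every $t$. The construction looks only at the pairs, and never at the signs. It gathers traffic level by level, as in buy-at-bulk network design [9].

A *hub* has a level and a location in $P$. Pair $t$ is *long* on level $j$ if $\ell_t>4r_j$, and *short* otherwise. This is its *type* on that level.

Each hub counts the endpoints of each type that *register* with it. The $m$-th one joins the hub's *ring* of that type and of *rank* $k=\lfloor\log_4m\rfloor$. A ring is created when it is first needed, and it is located at its hub. A ring of rank $k$ receives at most $3\cdot4^k$ endpoints.

Let $A=10^6$. A short ring on level $j$ is *crowded* if, at its creation, at least $A$ earlier short rings of the same level and rank lie within distance $12r_j$.

For a ring $v$ of level $j$ and type $\theta$, the hub $\mathsf{next}(v,k)$ is chosen at its first use and never changes. It is any hub of level $j+1$ and *color* $(\theta,k)$ within distance $36r_j$ of $v$. If there is none, we create one at the location of $v$. Hence hubs of level $j+1$ with the same color are more than $36r_j$ apart.

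**Algorithm 1** Route$(a_t,b_t)$

1. If $\ell_t=0$, return the empty route. Otherwise let $j$ be largest with $r_j\le\ell_t/n$. Place each endpoint on a new, uncolored hub of level $j$ at its own location.
2. If both endpoints are on the same hub, stop.
3. Register each endpoint with its hub. Let $u,v$ be the two rings, where $\mathrm{rank}(u)\le\mathrm{rank}(v)$, and let $k=\mathrm{rank}(u)$.
4. If the pair is long, move the endpoints to $\mathsf{next}(u,k)$ and $\mathsf{next}(v,\mathrm{rank}(v))$.
5. If it is short and $u$ is crowded, move them to $\mathsf{next}(u,k)$ and $\mathsf{next}(v,k)$.
6. If it is short and $u$ is not crowded, connect $u$ to $v$ directly and stop.
7. Increase $j$ by one and go to line 2.

A move from a ring $v$ to $\mathsf{next}(v,k)$ uses the *link* $(v,\mathsf{next}(v,k))$. Line 6 uses the link $(u,v)$. These links have level $j$ and rank $k$. The uses of a link of rank $k$ are cut into consecutive batches of $4^k$. Each batch gets its own edge, with $2^k$ slots, at its first use.

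By induction, an endpoint is within $r_j$ of its hub on level $j$. So the two hubs of a short pair are within $6r_j$ of each other, and edges of level $j$ have length at most $36r_j$. Every pair that uses an edge of level $j$ has registered an endpoint in the ring at the first end of the edge. We call this the *near endpoint*. A route has at most two edges per level and repeats no edge.

Let $w_e$ and $j(e)$ be the number of slots and the level of edge $e$, and put $B=\sum_e w_e\,r_{j(e)}$.

**Lemma 9.** *Algorithm 1 runs in polynomial time, and $B=O(\Psi)$.*

To prove this, let $W_j$ be the sum of $2^{\mathrm{rank}(v)}$ over the rings $v$ of level $j$. The *load* of a hub is the number of endpoints that reach it. Let $H_j$ be the sum of $\sqrt{\text{load}}$ over the hubs of level $j$. The rings created by $m$ registrations of one type at one hub contribute at most $2\sqrt m$ to $W_j$. Hence $W_j\le3H_j$.

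A pair that uses links of rank $k$ on level $j$ uses at most two of them, and has just joined a ring of rank $k$. Therefore
$$\sum_{\text{uses of links of level }j}2^{-\mathrm{rank}}\le6W_j.\tag{1}$$

**Claim 10.** *The edges of level $j$ have at most $(2A+8)W_j$ slots in total.*

*Proof.* At most $A$ uncrowded short rings of one rank lie within $6r_j$ of a given point. Otherwise the last one created would be crowded.

Charge the links $(v,\mathsf{next}(v,k))$ and $(u,v)$ to $v$. Then $v$ is charged at most $A+1$ links of each rank $k\le\mathrm{rank}(v)$, and none of larger rank. So the sum of $2^{\mathrm{rank}}$ over all links of level $j$ is at most $2(A+1)W_j$. A link of rank $k$ with $x$ uses has $2^k\lceil x/4^k\rceil\le2^k+x2^{-k}$ slots. The claim now follows from (1). ∎

**Claim 11.** *If $n_j$ pairs start on level $j$, then $H_{j+1}\le H_j/80+1500D_j+2n_{j+1}$.*

*Proof.* The uncolored hubs contribute $2n_{j+1}$. A hub with color $(\theta,k)$ and load $x$ contributes $\sqrt x\le x2^{-k}/3000+750\cdot2^k$. Let $Z_\theta$ be the sum of $2^k$ over the hubs of level $j+1$ with a color $(\theta,k)$. By (1),
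$$H_{j+1}\le2n_{j+1}+W_j/500+750(Z_{\rm short}+Z_{\rm long}).$$

A hub of color $(\text{short},k)$ is created within $6r_j$ of a crowded ring of rank $k$. So at least $A$ rings of level $j$ and rank $k$ lie within $18r_j$ of it. For different hubs of this color, these sets of rings are disjoint. Thus $Z_{\rm short}\le W_j/A$.

A hub of color $(\text{long},k)$ is created at the location $p$ of a long ring of rank $k$, so $|U_j(p)|\ge4^k$. Scan the hubs with long colors by decreasing rank. Keep a hub if it is more than $4r_j$ from all hubs kept so far. A kept hub has at most one hub of each long color within $4r_j$. So a kept hub of rank $k$, together with the hubs discarded because of it, contributes less than $2\cdot2^k$. Thus $Z_{\rm long}\le2D_j$.

Finally, $(1/500+750/A)\,W_j\le H_j/80$. ∎

*Proof of Lemma 9.* The proofs above apply to every prefix of the pairs, even if the last pair were to climb forever. A pair is long on only $O(\log n)$ of the levels that it visits. If no long pair visits level $j$ and $n_{j+1}=0$, then $Z_{\rm long}=0$, and the last proof gives $H_{j+1}\le H_j/80$. Also, $H_j$ is either zero or in $[1,2n]$. So only $O(n\log n)$ levels are used, and the running time is polynomial.

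Multiply Claim 11 by $r_{j+1}=40r_j$ and sum over $j$. This gives
$$\sum_jr_jH_j=O\Big(\Psi+\sum_t\ell_t/n\Big)=O(\Psi).$$
By Claim 10, $B=O(\sum_jr_jH_j)$. ∎

### 2.3 Filling the slots – Proof of Theorem 7

Keeping a reserve of supply at every scale is also a theme of Kanoria's algorithm for uniform arrivals [14]. Here the reserves are borrowed from future requests, and higher levels have priority.

Label $u$ is *eligible* for an edge of level $j$ if $S_u$ is within $r_j$ of the first end of that edge. To *fill* a slot of this edge in step $t$, we take the largest eligible label $u\ge t$ that is not in a slot of level $j$ or higher. We move it to the slot, and call this an *acquisition* on level $j$. If the label came from a slot of a lower level, we fill that slot in turn. If no label qualifies, the slot stays empty and its edge is *closed* for good.

Step $t$ of the algorithm is as follows.

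1. Run Algorithm 1. Fill the slots of all new edges, placing the slots at the first ends.
2. If label $t$ is in a slot, close the edge of that slot and move the label back to $S_t$.
3. Send label $t$ along its route from $S_t$ to $R_t$. Cross open edges as in Section 2.1, and pay to cross closed edges.

All slots of an open edge are full, so the last step is well defined.

**Claim 12.** *Suppose that $e$ is closed when label $t$ crosses it, and that $S_t$ is the near endpoint. Then label $t$ has been acquired on level $j(e)$ or higher.*

*Proof.* Label $t$ is eligible for $e$. If $e$ was closed because no label qualified, then $t$ was in a slot of level at least $j(e)$ at that moment. Otherwise a slot of $e$ held some label $t'\le t$ until step $t'$. If $t'=t$, we are done. If $t'<t$, then $t$ was passed over when the slot acquired $t'$. So $t$ was in a slot of level at least $j(e)$ at that time. ∎

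We now bound the three kinds of movement.

**Borrowing and returning.** A new slot starts a chain of acquisitions on strictly decreasing levels. So the sum of $r_j$ over all acquisitions is at most $2B$. While label $u$ is in a slot of level $j$, it is within $37r_j$ of $S_u$. Hence an acquisition on level $j$, together with a possible return to $S_u$, costs $O(r_j)$. The total is $O(B)$.

**Open edges.** The pairs that use $e$ do not depend on the signs, and there are at most $w_e^2$ of them. Their directions are independent and uniform. Until it is closed, $e$ follows the process of Lemma 8, since refilling a slot does not change its position. So blocked crossings of open edges cost $O(B)$ in expectation.

**Closed edges.** Call a crossing by label $t$ *outbound* if $S_t$ is the near endpoint, and *inbound* otherwise. Let $Q_e$ be the largest excess of inbound over outbound crossings in any suffix of the crossings of $e$. By Doob's inequality for the simple random walk, $\mathbb EQ_e\le2w_e$.

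The crossings of $e$ after it is closed form a suffix. Their number is therefore at most $Q_e$ plus twice the number of outbound ones among them. The terms $Q_e$ cost $O(B)$ in expectation. By Claim 12, if label $t$ makes outbound crossings of closed edges, their total length is $O(r_j)$, where $j$ is the highest level on which $t$ was acquired. These lengths also sum to $O(B)$.

The expected movement is $O(B)$, and Lemma 9 completes the proof of Theorem 7. ∎

## 3 Charging the Rings to the Optimum

This section proves the following inequality.

**Theorem 13.** *In every metric space, $\Psi\le O(\sqrt{\log n}\,(\log\log n)^{3/2})\cdot\Delta$.*

Like Ajtai, Komlós and Tusnády [1], we build a dual solution from bumps of all radii with random coefficients. In a general metric, a point may have so many neighbors that, for one of them, the slopes of all levels add up. We therefore modify the bumps first, so that this rarely happens.

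Let $K=O(\log n)$ be the least power of two with $K\ge\max\{1024,\ln(2n)\}$. Then $|P|\le e^K$. We renumber the levels from coarse to fine. Let $\rho_0$ be the largest $r_j$ below $\ell/4$, and let $\rho_i=40^{-i}\rho_0$.

For each $0\le i<K$, fix an optimal set $V$ in Definition 5 for radius $\rho_i$. Each $p\in V$ gives a *site* $v=(i,p)$. Let $U_v$ be its set of pairs, and let $\omega_v=\rho_i\sqrt{|U_v|}$. We drop the sites with $U_v=\emptyset$. The levels $i\ge K$ contribute at most $4n\rho_K\le\rho_0$ to $\Psi$, while level $0$ contributes at least $\rho_0$. So
$$\sum_v\omega_v\ge\Psi/2.\tag{2}$$

Let $\psi(s)$ equal $1$ on $[0,1]$, $\cos^2(\pi(s-1)/2)$ on $[1,2]$, and $0$ beyond. Let $\mathcal H$ be the Euclidean space with one coordinate per site. Define $F:P\to\mathcal H$ by
$$F_{(i,p)}(x)=\rho_i\,\psi\big(d(x,p)/\rho_i\big).$$
Write $F_i$ for the coordinates of level $i$. They have disjoint supports, so $\|F_i(x)\|\le\rho_i$ and $F_i$ is $3$-Lipschitz.

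Let $\Pi_i$ be the projection onto levels $i,\dots,K-1$, and define the norm $\|z\|_\diamond=\max_i\|\Pi_iz\|/\rho_i$. Then $\|F(x)\|_\diamond\le1.01$.

**Definition 14.** A map $G:P\to\mathcal H$ is *$\Lambda$-flat* if, for every $x\in P$, we have $\|G(x)-F(x)\|_\diamond\le1/10$ and the set of *chords*
$$C_x=\{0\}\cup\Big\{\frac{G(y)-G(x)}{d(x,y)}\ :\ y\in P,\ d(x,y)>\rho_{K+1}\Big\}$$
has $\mathsf w(C_x)\le\Lambda$.

Theorem 13 follows from the next two lemmas.

**Lemma 15.** *If a $\Lambda$-flat map exists for some $\Lambda>0$, then $\Psi=O(\Lambda\Delta)$.*

**Lemma 16.** *There is always an $O(\sqrt K\log^{3/2}K)$-flat map.*

### 3.1 A dual solution – Proof of Lemma 15

The same sign $\varepsilon_t$ affects many levels. We first show that it can be shared among them with only a constant loss. Let $\mathcal M$ be the compact convex set of matrices with rows $M_1,\dots,M_n\in\mathcal H$ such that
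$$\|M_t-(F(a_t)-F(b_t))\|_\diamond\le1/2\quad\text{for all }t.$$

**Claim 17.** *There is a matrix $Z$ of operator norm at most $1$ such that $\sum_t\langle Z_t,M_t\rangle=\Omega(\Psi)$ for all $M\in\mathcal M$.*

*Proof.* For fixed $M$, the maximum of this sum over $Z$ is the sum $\|M\|_*$ of the singular values of $M$. By the minimax theorem, it suffices to show that $\|M\|_*=\Omega(\Psi)$ for every $M\in\mathcal M$. We use the determinant potential from online regression [4].

Let $M^v$ be the column of site $v=(i,p)$. Let $u\in\mathbb R^n$ be the unit vector with entries $\pm|U_v|^{-1/2}$ on $U_v$, positive exactly when $a_t$ is the endpoint near $p$. The bump $F_v$ equals $\rho_i$ at the endpoint near $p$, and it vanishes at the other one. Also $\|M_t\|_\diamond\le3$. Hence
$$\langle u,M^v\rangle\ge\omega_v/2\qquad\text{and}\qquad\|\Pi_iM^\top u\|\le3\omega_v.$$

Order the sites from fine to coarse. For $\tau>0$, let $E_v=\tau^2I+\sum_{v'\text{ before }v}M^{v'}(M^{v'})^\top$. By Cauchy–Schwarz,
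$$(M^v)^\top E_v^{-1}M^v\ge\frac{\langle u,M^v\rangle^2}{u^\top E_vu}\ge\frac{\omega_v^2/4}{\tau^2+9\omega_v^2}.$$
This is at least $1/40$ when $\tau\le\omega_v$. Adding the columns one at a time, we get
$$\ln\det(I+\tau^{-2}MM^\top)=\sum_v\ln\big(1+(M^v)^\top E_v^{-1}M^v\big)\ge\ln\tfrac{41}{40}\cdot|\{v:\omega_v\ge\tau\}|.$$
Integrate over $\tau>0$, using $\int_0^\infty\ln(1+s^2/\tau^2)\,d\tau=\pi s$. We obtain $\pi\|M\|_*\ge\ln\frac{41}{40}\sum_v\omega_v$, and (2) finishes the proof. ∎

Let $G$ be $\Lambda$-flat, and put $\lambda=100\Lambda$. Define the random $\lambda$-Lipschitz function
$$f(x)=\max_{y\in P}\big(\langle\varepsilon,ZG(y)\rangle-\lambda\,d(x,y)\big).$$
Let $y(x)$ be a maximizer closest to $x$, with ties broken in a fixed way.

If $d(x,y(x))>\rho_{K+1}$, then $\max_{z\in C_x}\langle\varepsilon,Zz\rangle>\lambda$. By Fact 6 and Markov's inequality, this has probability at most $1/50$. Conditioned on the value of one sign, it has probability at most $1/25$. Even in this case, $\|G(y(x))-F(x)\|_\diamond\le3$.

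If $d(x,y(x))\le\rho_{K+1}$, then $\|F(y(x))-F(x)\|_\diamond\le\max_i3\sqrt{K-i}\,\rho_{K+1}/\rho_i<0.01$. So $\|G(y(x))-F(x)\|_\diamond\le0.11$.

It follows that $\mathbb E[G(y(x))\mid\varepsilon_t]$ is within $0.11+3/25<1/4$ of $F(x)$ in this norm. Hence the rows
$$M_t=\mathbb E[G(y(a_t))\mid\varepsilon_t=-1]-\mathbb E[G(y(b_t))\mid\varepsilon_t=1]$$
form a matrix in $\mathcal M$.

Fix all signs except $\varepsilon_t$, and write $f_\pm,y_\pm$ for the outcomes when $\varepsilon_t=\pm1$. Substituting each maximizer into the other maximum gives
$$\langle Z_t,G(y_-(x))\rangle\le\tfrac12\big(f_+(x)-f_-(x)\big)\le\langle Z_t,G(y_+(x))\rangle.$$
Use the left inequality at $a_t$ and the right one at $b_t$. This yields $\mathbb E[\varepsilon_t(f(a_t)-f(b_t))]\ge\langle Z_t,M_t\rangle$.

Finally, $\sum_t\varepsilon_t(f(a_t)-f(b_t))=\sum_t(f(R_t)-f(S_t))\le\lambda\,\mathsf{match}(R,S)$. So $\lambda\Delta\ge\sum_t\langle Z_t,M_t\rangle=\Omega(\Psi)$. ∎

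### 3.2 Flattening the bumps – Proof of Lemma 16

Our tool moves each point of a finite set only slightly, and makes the image of a tiny ball around it narrow. The proof is in Appendix A.

**Lemma 18.** *Let $Y$ be a set of at most $e^K$ points in a Euclidean space. Let $\sigma>0$ and $1/K\le\delta\le1$, and let $1\le m\le K$ be an integer. There is a $(1+\delta)$-Lipschitz map $T$ of the space to itself such that, for all $z\in Y$:*

1. *$\|T(z)-z\|\le\sigma\sqrt K$, and*
2. *$\mathsf w\big(T(\mathsf{ball}(z,s))\big)\le5s\sqrt{K/(\delta m)}$ for all $0<s\le\sigma2^{-m}/(16K^2)$.*

Let $L=\log_2K$ and $\delta=1/L$, and let $m_0$ be the power of two in $[L,2L)$. Form a binary tree of dyadic intervals of levels, with root $[0,K)$ and leaves of length $m_0$. We define maps $G_I$, with values in the coordinates of $I$, from the leaves up.

For a leaf $I$, let $G_I=(F_i)_{i\in I}$. For an inner node $I=[\alpha,\alpha+m)$ with children $I'$ and $I''$, let
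$$\hat G_I=(G_{I'},G_{I''}),\qquad G_I=T_I\circ\hat G_I.$$
Here $T_I$ comes from Lemma 18 with $Y=\hat G_I(P)$, $\sigma=\rho_{\alpha+2m}$, and this $m$. Let $G=G_{[0,K)}$. Since $(1+\delta)^L\le3$, both $G_I$ and $\hat G_I$ are $9\sqrt{|I|}$-Lipschitz.

**Distance from $F$.** The difference $G-F$ is the sum of $G_I-\hat G_I$ over fewer than $K$ inner nodes. The projection $\Pi_i$ kills the term of $I=[\alpha,\alpha+m)$ unless $\alpha+m>i$. In that case the term has norm at most $\sqrt K\,40^{-m}\rho_i\le K^{-4}\rho_i$. Hence $\|G(x)-F(x)\|_\diamond\le K^{-3}\le1/10$.

**Width of a ball.** Fix $x\in P$ and an integer $0\le h\le K$. Let $N_h=\{y\in P:d(x,y)\le\rho_h\}$. We show that
$$\mathsf w(G(N_h))=O\big(\rho_h\sqrt K\,L^{3/2}\big).\tag{3}$$

Call an inner node $[\alpha,\alpha+m)$ *old* if $\alpha+3m\le h$. Descend from the root, and stop at old nodes and at leaves. Let $\mathcal I$ be the set of nodes where we stop. By Fact 6,
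$$\mathsf w(G(N_h))\le(1+\delta)^L\sum_{I\in\mathcal I}\mathsf w(G_I(N_h)).$$
Every $[\alpha,\alpha+m)\in\mathcal I$ has a parent that is not old, so $\alpha>h-6m$. There are three cases.

- *Old nodes.* At most three of each length lie in $\mathcal I$, so there are at most $3L$. The set $\hat G_I(N_h)$ lies in the ball of radius $s=9\sqrt m\,\rho_h$ around $\hat G_I(x)$. Since $20^m\ge K^4$, we have $s\le9\sqrt K\,40^{-m}\sigma\le\sigma2^{-m}/(16K^2)$. By Lemma 18, each such node contributes at most $45\rho_h\sqrt{KL}$.
- *Leaves with $\alpha<h$.* There are at most six. By Fact 6(3), each contributes at most $3\sqrt{m_0}\,\rho_h\sqrt{2K}$.
- *Leaves with $\alpha\ge h$.* Here $\|G_I(y)\|\le2\rho_\alpha$ for all $y$. Together these leaves contribute $O(\rho_h\sqrt K)$.

Adding the three cases proves (3).

**Width of the chords.** Split $C_x$ into $K+2$ classes, and put $0$ in each. For $0\le h\le K$, class $h$ contains the chords with $\rho_{h+1}<d(x,y)\le\rho_h$. They lie in the convex hull of $(40/\rho_h)(G(N_h)-G(x))$. By (3), the class has width $O(\sqrt K\,L^{3/2})$.

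The last class contains the chords with $d(x,y)>\rho_0$. These have norm at most $3$, so the class has width $O(\sqrt K)$. All chords have norm at most $9\sqrt K$. By Fact 6(3), taking the union of the classes adds only $O(\sqrt{KL})$. ∎

### 3.3 The competitive ratio – Proof of Theorem 1

We now take expectations over the pairs as well. The samples and the requests have the same distribution, so $\mathbb E\,\mathsf{match}(X,S)=\mathrm{OPT}$. By the triangle inequality, $\mathbb E\Delta\le2\,\mathrm{OPT}$. Theorems 7 and 13 bound the expected cost of the algorithm by
$$\mathrm{OPT}+O(\mathbb E\Psi)\le O\big(\sqrt{\log n}\,(\log\log n)^{3/2}\big)\cdot\mathrm{OPT}.\qquad∎$$

## 4 A Tight Ratio for Euclidean Inputs – Proof of Theorem 2

For Euclidean inputs, we show that $F$ itself is $O(\sqrt K)$-flat. The theorem then follows from Lemma 15, exactly as in Section 3.3.

Each bump of level $i$ is differentiable on the whole space. Its gradient has norm at most $2$ and is $O(1/\rho_i)$-Lipschitz, with constants independent of the dimension. Fix $x\in P$, and let $J_i$ be the Jacobian of $F_i$ at $x$. It has at most one nonzero row.

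Let $y=x+su$, where $s>0$ and $\|u\|=1$. At most two bumps of each level are nonzero at $x$ or $y$. So if $\rho_i\ge s$, then
$$\|F_i(y)-F_i(x)-sJ_iu\|=O(s^2/\rho_i).$$
If $\rho_i<s$, then $\|F_i(y)-F_i(x)\|\le2\rho_i$. Summing two geometric series gives
$$\frac{F(y)-F(x)}{s}=\sum_{i:\,\rho_i\ge s}J_iu+\xi_y,\qquad\|\xi_y\|=O(1).$$

The vectors $\xi_y$, together with $0$, have width $O(\sqrt K)$ by Fact 6(3). The inner product of the first term with $g$ is at most $\max_h\|\sum_{i\le h}J_i^\top g\|$. The vectors $J_i^\top g$ depend on disjoint coordinates of $g$, so they are independent. They have mean zero and $\mathbb E\|J_i^\top g\|^2\le4$. By Doob's inequality, the maximum has expectation at most $4\sqrt K$. Hence $\mathsf w(C_x)=O(\sqrt K)$. ∎

## A Proof of Lemma 18

We average proximal maps [18] with an entropy penalty over $m$ different temperatures. For a distribution $q$ on $Y$ with mean $\mu(q)$, a point $z$, and $\beta>0$, let
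$$\mathcal E_z(q)=\tfrac12\|\mu(q)-z\|^2+\tfrac\delta2\,\mathbb E_{y\sim q}\|y-z\|^2,\qquad\Phi_z(q)=\beta\,\mathcal E_z(q)+\mathrm{KL}(q\,\|\,\mathrm{uniform}).$$
The function $\Phi_z$ has a unique minimizer $q$, which has full support. Put $T_\beta(z)=\mu(q)$. Our map is
$$T=\frac1m\sum_{k=1}^mT_{\beta_k},\qquad\beta_k=4^k/\sigma^2.$$

**Lipschitz constant.** Fix $\beta$. Let $q,q'$ be the minimizers for $z,z'$, and let $\mu,\mu'$ be their means. The first-order condition at $q$ gives
$$\Phi_z(q')-\Phi_z(q)=\tfrac\beta2\|\mu'-\mu\|^2+\mathrm{KL}(q'\|q).$$
Add the same identity with the roles reversed. The only term of $\Phi_z(q)$ that involves both $z$ and $q$ is $-\beta(1+\delta)\langle\mu(q),z\rangle$. So
$$\beta(1+\delta)\langle\mu'-\mu,z'-z\rangle=\beta\|\mu'-\mu\|^2+\mathrm{KL}(q'\|q)+\mathrm{KL}(q\|q').$$
Hence each $T_\beta$ is $(1+\delta)$-Lipschitz, and so is $T$. Since $1+\delta\le2$ and $2ab-a^2\le b^2$, we also get
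$$\mathrm{KL}(q'\|q)\le\beta\|z'-z\|^2.\tag{4}$$

**Displacement.** From now on fix $z\in Y$, and let $\varphi(\beta)=\min\Phi_z$. The point mass at $z$ shows that $0\le\varphi(\beta)\le K$. Hence
$$\|T_\beta(z)-z\|\le\sqrt{2K/\beta},\tag{5}$$
which proves item 1.

**Second moments.** Let $q_k$ be the minimizer for $\beta_k$, and put $V_k=\beta_k\,\mathbb E_{q_k}\|y-z\|^2$. Using $q_k$ as a candidate for $\beta_{k-1}=\beta_k/4$ gives
$$\varphi(\beta_k)-\varphi(\beta_{k-1})\ge\tfrac34\beta_k\,\mathcal E_z(q_k)\ge\tfrac38\delta V_k.$$
Let $\bar V=K/(\delta m)\ge1$. Summing over $k$, we find that the average of the $V_k$ is at most $3\bar V$.

**Tails.** Fix $k$, and write $\beta=\beta_k$, $q=q_k$ and $\chi(y)=\sqrt\beta\,\|y-z\|$. By the first-order condition and (5),
$$q(y)\le\frac{q(y)}{q(z)}=\exp\Big(-\beta\langle\mu(q)-z,y-z\rangle-\tfrac\delta2\chi^2\Big)\le\exp\Big(\sqrt{2K}\,\chi-\tfrac\delta2\chi^2\Big)\le\exp\Big(\tfrac{2K}\delta-\tfrac\delta4\chi^2\Big).$$

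We claim that for $0<\kappa\le\delta^2/(512K)$,
$$\ln\mathbb E_q\,e^{\kappa\chi^2}\le\kappa(2V_k+1).\tag{6}$$
The points with $\kappa\chi^2\le1$ contribute at most $1+2\kappa V_k$ to the expectation. There are at most $e^K$ other points. By the bound on $q(y)$, they contribute at most
$$\exp\Big(\frac{3K}\delta-\frac\delta{8\kappa}\Big)\le\exp\Big(-\frac\delta{16\kappa}\Big)\le\frac{512\kappa^2}{\delta^2}\le\kappa.$$
This proves (6).

**Width.** Let $\theta=\beta s/\sqrt{\bar V}$ and $\kappa=\beta s^2/(2\bar V)$. The bound on $s$ gives $\kappa\le1/(512K^4)$, so (6) applies. Let $\|z'-z\|\le s$. The Gibbs variational inequality $\mathbb E_{q'}h\le\mathrm{KL}(q'\|q)+\ln\mathbb E_qe^h$, together with (4), gives
$$\theta\,\langle g,T_\beta(z')-z\rangle\le\beta s^2+\ln\mathbb E_q\,e^{\theta\langle g,y-z\rangle}.$$
The right side does not depend on $z'$. Take the supremum over $z'$, and then the expectation over $g$. Since $\mathbb E_g\,e^{\theta\langle g,y-z\rangle}=e^{\kappa\chi^2}$, Jensen's inequality and (6) give
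$$\mathsf w\big(T_{\beta_k}(\mathsf{ball}(z,s))\big)\le\frac{\beta s^2+\kappa(2V_k+1)}\theta=s\sqrt{\bar V}+\frac{s(2V_k+1)}{2\sqrt{\bar V}}.$$
By Fact 6(1), the width for $T$ is at most the average of these bounds over $k$. This average is at most $5s\sqrt{\bar V}$, which proves item 2. ∎

## B Proof of Theorem 3

The construction is that of [19]. Let $n=2^m-1$, and place the servers at $1,\dots,n$. In round $j=1,\dots,m$, split $[0,2^m]$ into $k=2^{m-j}$ intervals of length $2^j$. Each interval issues one independent uniform request.

At the start of round $j$ there are $2k-1$ free servers, which cut $[0,2^m]$ into $2k$ segments. The integral of the distance to the nearest free server is at least $\frac14\sum(\text{length})^2\ge4^m/(8k)$. The requests of the round have total density $2^{-j}$. So each round costs any online algorithm at least $2^m/8$ in expectation.

For $x\in[0,2^m)$, let $N(x)$ be the number of requests in $[0,x]$. Its mean is $x(1-2^{-m})$, which is within $1$ of $\lfloor x\rfloor$. Each round adds at most $1/4$ to its variance. Therefore
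$$\mathrm{OPT}=\int_0^{2^m}\mathbb E\,\big|N(x)-\lfloor x\rfloor\big|\,dx\le2^m\big(1+\sqrt m/2\big).$$
The competitive ratio is at least $m/(8+4\sqrt m)=\Omega(\sqrt{\log n})$. ∎
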